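\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tp}{\widetilde\psi}
\newcommand{\tf}{\widetilde\phi}
\newcommand{\W}{\widehat W_{\beta_p}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cp}{cap}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]

\title{The Wulff crystal of the infinite percolation cluster has no facet in dimension three, but has facets in higher dimensions}
\author{Claude}
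\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract:} In supercritical bond percolation on $\Z^d$, the subgraphs of the infinite cluster that realise the anchored isoperimetric profile converge to a convex body, the Wulff crystal of the flow constant. At $p=1$ this body is a cube. For $d=3$, we prove that it has no facet, in any direction and for any $p\in(p_c(3),1)$. For $d\ge4$ and $p$ close to $1$, we prove that it has facets, and that they cover most of its boundary.

\medskip
\noindent\textsc{Ams msc 2010:} primary 60K35, secondary 82B43, 82B44

\section{Introduction}

The isoperimetric problem on a graph asks for the sets of given size with the smallest edge boundary. On $\Z^d$, large solutions look like cubes. We are interested in what remains of the faces of the cube when edges are removed at random.

Let each edge of $\Z^d$ be open with probability $p>p_c(d)$, independently of the others. We write $\cC_p$ for the infinite open cluster and $\theta_p$ for its density. On the event $\{0\in\cC_p\}$, the anchored isoperimetric profile is
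$$\varphi_n(p)=\min\left\{\frac{|\partial^oH|}{|H|}:\ 0\in H\subset\cC_p,\ H\text{ connected},\ |H|\le n^d\right\},$$
where $\partial^oH$ is the set of open edges leaving $H$.

In \cite{BLPR}, Biskup, Louidor, Procaccia and Rosenthal proved for $d=2$ that $n\varphi_n(p)$ converges and that the rescaled minimisers have a deterministic limit shape. In \cite{Go}, Gold treated a modified Cheeger constant for $d\ge3$, and in \cite{D1}, Dembin treated $\varphi_n(p)$ for all $d\geq2$. The limit shape is a dilate of the Wulff crystal
$$\W=\{\xi\in\R^d:\ \xi\cdot v\le\beta_p(v)\text{ for all }v\in\R^d\},$$
where the norm $\beta_p$ is the flow constant, recalled in section \ref{s2}. In \cite{GMPT}, Garet, Marchand, Procaccia and Th\'eret showed that the planar crystal is continuous in $p$. In \cite{D2}, Dembin showed that the norm, the crystal and the limit of the profile are locally Lipschitz on $(p_c(d),1)$.

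These results do not describe the crystal at a fixed $p$. Its \emph{face} with normal $v\neq0$ is $\{\xi\in\W:\xi\cdot v=\beta_p(v)\}$, which is also the subdifferential of $\beta_p$ at $v$. A \emph{facet} is a face of dimension $d-1$. Gold asked whether the crystal has facets, and how the answer depends on $p$ \cite[Section 1.5]{Go}. Our first theorem answers this question in dimension three.

\begin{thm}[No facet in dimension three]\label{T1}
Let $d=3$. For every $p\in(p_c(3),1)$, the crystal $\W$ has no facet.
\end{thm}

\noindent Thus any positive density of closed edges destroys all the faces of the cube. The second theorem shows that this does not happen in higher dimensions.

\begin{thm}[Facets in dimension four and higher]\label{T2}
Let $d\ge4$ and $\varepsilon\in(0,1)$. There exists $p_0<1$ such that, for $p\ge p_0$, the face of $\W$ with normal $\be_d$ contains $[-1+\varepsilon,1-\varepsilon]^{d-1}\times\{\beta_p(\be_d)\}$. The $2d$ facets normal to the axes cover a proportion at least $(1-\varepsilon)^{d-1}$ of the boundary of $\W$.
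\end{thm}

\noindent The contrast can also be read on the energy per unit size of a step in a horizontal cutset,
$$\gamma(p)=\lim_{\varepsilon\downarrow0}\frac{\beta_p(\be_d+\varepsilon\be_1)-\beta_p(\be_d)}{\varepsilon}\,.$$

\begin{thm}[Step energy]\label{T3}
If $d=3$ and $p\in(p_c(3),1)$, then $\beta_p$ is differentiable at $\be_3$ and at $(1,1,1)$, and $\gamma(p)=0$. If $d\ge4$, then $\gamma(p)\to\gamma(1)=1$ as $p\to1$.
\end{thm}

\begin{rk}
Without disorder, the three-dimensional Ising crystal does have facets at low temperature \cite{BEF}. Huse and Henley \cite{HH} predicted that weak bond disorder roughens interfaces for $d=3$ but not for $d\geq4$. Bovier and K\"ulske proved forms of this prediction for solid-on-solid models \cite{BK1,BK2}. Bassan, Gilboa and Peled \cite{BGP} proved that horizontal minimal cutsets are localised when $d\ge4$ and the capacities are concentrated and bounded away from zero. These theorems concern the fluctuations of a horizontal interface, whereas ours concern the dependence of the surface tension on the slope.
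\end{rk}

\begin{rk}
For $d=2$, cutsets are dual paths, and the absence of facets amounts to the differentiability of a time constant. This is obtained in the preprint \cite{OA} for gamma weights, and in \cite{JRS} for last passage percolation. We do not use these arguments. For $d=3$, we do not exclude faces that are segments, so we do not prove that $\beta_p$ is differentiable in every direction. For $d\geq4$, we say nothing about $p$ close to $p_c(d)$.
\end{rk}

To prove Theorem \ref{T1}, we pin minimal surfaces to their planes by a weak quadratic potential, and we study the root mean square $R$ of their displacement. A change of measure in the spirit of Aizenman and Wehr \cite{AW} shows that $R$ diverges as the potential is removed. A facet provides stationary flows that are almost tangent to the surfaces. With their help, we show that the typical displacement is $o(R)$ and that large displacements carry a negligible part of $R^2$, which is absurd. The link between faces and flows is classical in periodic media \cite{CGN}, and the pinned surfaces are an analogue of the massive corrector of stochastic homogenisation \cite{GO}. For Theorem \ref{T2}, we shift the environment column by column, an idea of \cite{BGP} which adapts the argument of Ding and Zhuang \cite{DZ} and the coarse graining of \cite{FFS}. Closed edges allow cutsets with arbitrarily many layers, and we handle this with a weighted concentration inequality.

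The paper is organised as follows. Section \ref{s2} describes $\beta_p$ in terms of stationary flows. The pinned surfaces are built in section \ref{s3}, and the consequences of a facet are drawn in section \ref{s4}. Section \ref{s5}, which relies only on section \ref{s2}, treats $d\ge4$. The three theorems are deduced in section \ref{s6}.

\section{The norm $\beta_p$ and stationary flows}\label{s2}

Let $A$ be a $(d-1)$-dimensional rectangle with unit normal $v$, and consider the cylinder $A+[-h,h]v$. Its boundary vertices are those with a neighbour outside it. Let $\tau_p(A,h)$ be the least number of open edges in a set that separates, inside the cylinder, the boundary vertices below $A$ from those above $A$.

\begin{prop}[\cite{RT}; see {\cite[Proposition 1]{D2}}]\label{P1}
If $h(n)\to\infty$, then $\E[\tau_p(nA,h(n))]/\mathcal H^{d-1}(nA)$ converges to a limit $\beta_p(v)$ that does not depend on $A$ or $h$. For $p>p_c(d)$, its homogeneous extension is a norm.
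\end{prop}

We set $t_e=1$ if $e$ is open and $t_e=0$ otherwise. The \emph{base} of $e=\langle x,x+\be_i\rangle$ is $x$. Unless stated otherwise, the edges of a set are those with their base in it. We write $\nabla_ef=\nabla_if(x)=f(x+\be_i)-f(x)$, and we index other functions of edges in the same two ways. The capacity of a set of vertices is $\cp(A)=\sum_et_e|\nabla_e\ind_A|$. For infinite sets, only differences of capacities of sets that differ in finitely many vertices are used.

A \emph{flow} is a function $\sigma$ on the edges with $|\sigma_e|\le t_e$. Its divergence is $\dv\sigma(x)=\sum_i(\sigma_i(x)-\sigma_i(x-\be_i))$, so that $\sum\sigma\nabla f=-\sum f\dv\sigma$ when $f$ has finite support. A field is \emph{stationary} if it is a measurable function of $t$ that commutes with translations. For such a field, $\|\psi\|_q$ is the $L^q(\Prb)$ norm of $\psi(0)$.

\begin{prop}[Stationary description]\label{P2}
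The crystal $\W$ is the set of the means $(\E\sigma_i(0))_{i\le d}$ of the stationary divergence-free flows. Moreover,
\begin{equation}\label{cell}
\beta_p(v)=\inf_\psi\sum_i\E\big[t_i(0)\,|v_i+\nabla_i\psi(0)|\big],
\end{equation}
where $\psi$ ranges over the integrable, or equivalently the bounded, stationary fields.
\end{prop}

\begin{proof}
The set $K$ of these means is convex and symmetric, and it is compact by weak-$*$ compactness. The infimum in \eqref{cell} is the distance from $v$ to the space of gradients, for the seminorm $\sum_i\E[t_i(0)|F_i|]$ on $L^1(\Prb)^d$. The linear forms that are dominated by this seminorm and vanish on gradients are exactly the stationary divergence-free flows. By the Hahn--Banach theorem, the infimum equals $\max_{\xi\in K}\xi\cdot v$. It remains to identify this maximum with $\beta_p(v)$. We take $|v|=1$ and $h=\sqrt n$.

Let $\sigma$ be a stationary divergence-free flow with mean $\xi$. Its fluxes through an optimal cutset and through $nA$ differ by $O(n^{d-2})$. The first is at most $\tau_p(nA,h)$, and the second has expectation $\xi\cdot v\,\mathcal H^{d-1}(nA)+O(n^{d-2})$. Hence $\xi\cdot v\le\beta_p(v)$.

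Conversely, the max-flow min-cut theorem gives a flow $f$ in the cylinder, of value $\tau_p(nA,h)$, which is divergence-free off the boundary. Its flux through each section $nA+sv$ with $|s|<h-1$ is $\tau_p(nA,h)+O(hn^{d-2})$. Average $f_i(x)$ over the vertices $x$ of the cylinder, evaluating each term in the configuration translated by $x$. This defines a stationary flow $\sigma^n$ with $\dv\sigma^n\to0$ uniformly and $\E\sigma^n(0)\cdot v\to\beta_p(v)$. A weak-$*$ limit point of $\sigma^n$ gives $\xi\in K$ with $\xi\cdot v=\beta_p(v)$.
\end{proof}

We shall also use Talagrand's inequality \cite{Ta}. For a product measure and a set $\mathcal S$, let
$$d(t,\mathcal S)=\sup_{\alpha\geq0,\ \|\alpha\|_2=1}\ \inf_{t'\in\mathcal S}\ \sum_e\alpha_e\ind_{t_e\ne t'_e}\,.$$
Then
\begin{equation}\label{tal}
\Prb(\mathcal S)\,\E\big[e^{d(t,\mathcal S)^2/4}\big]\le1.
\end{equation}
In particular, let $T$ be an infimum of functions of the form $a+\sum_{e\in E}t_e$ with $|E|\le N$. Then $T$ differs from its median by more than $\lambda$ with probability at most $4e^{-\lambda^2/4N}$.

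\section{Pinned surfaces in dimension three}\label{s3}

In this section and the next one, $d=3$, $p\in(p_c(3),1)$ and $v=(v_1,v_2,1)$ with $|v_1|,|v_2|\le1$. By symmetry, this covers all directions. We write $x=(u,x_3)$, we call $\{u\}\times\Z$ the \emph{column} of $u$, and we call $y(x)=v\cdot x$ the \emph{height} of $x$. The constants $c,C$ may depend on $p$ and $v$.

To an integrable stationary field $\psi$ we attach the function $\phi=y+\psi$, whose level sets we regard as surfaces, and the \emph{excess}
$$\cE(\psi)=\sum_i\E\big[t_i(0)|\nabla_i\phi(0)|\big]-\beta_p(v)\ge0.$$
Let $\sigma$ be a stationary divergence-free flow whose mean lies in the face with normal $v$. The \emph{slack} of a function $f$ on an edge $e$ is
$$S_e(f)=t_e|\nabla_ef|-\sigma_e\nabla_ef\ge0.$$
The expected slack of $\phi$ per vertex is $\cE(\psi)$.

Let $F:\R\to\R$ be $1$-Lipschitz, with $F'=0$ outside an interval of length $h\ge1$. Then $\sum_{k\in\Z}|F'(a+k)|\le2h$ for almost every $a$. By stationarity along $\be_3$, the sums over a column satisfy
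\begin{equation}\label{col}
\E\sum_x|F(\phi)-F(\phi')|\le2h\|\psi-\psi'\|_1,\qquad
\E\sum_e\frac{|\nabla_eF(\phi)|}{|\nabla_e\phi|}S_e(\phi)\le2h\,\cE(\psi).
\end{equation}
When $F$ is nondecreasing, the last summand is $S_e(F(\phi))$.

\begin{lem}[Pinned surfaces]\label{L1}
For every configuration and every $m\in(0,1]$, there is a unique bounded function $\psi=\psi_m$ such that, for some flow $\varsigma$,
\begin{equation}\label{EL}
\varsigma\nabla\phi=t|\nabla\phi|,\qquad\dv\varsigma=m\psi.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(a)] It is stationary and $\psi(0)$ has a symmetric law. It minimises $\cE(\psi)+\frac m2\|\psi\|_2^2$ among stationary fields, and the minimum $G(m)$ tends to $0$ as $m\to0$.
\item[(b)] If $A=\{\phi>s\}$ and $Z\subset A$ is finite, then $\cp(A\setminus Z)-\cp(A)\ge-m\sum_Z(y-s)_+$.
\item[(c)] If $t'\le t$ differ on finitely many edges, then $m\sum(\psi-\psi')^2\le\sum(t-t')|\nabla\phi'|$.
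\item[(d)] If $g$ is $1$-Lipschitz and $B$ is finite, then $\Var\big(|B|^{-1}\sum_Bg(\psi)\big)\le C/(m^2|B|)$.
\item[(e)] On a finite open cluster, $|\psi|$ is at most three times the diameter of the cluster.
\end{enumerate}
\end{lem}

\begin{proof}
Minimise $\sum t|\nabla\phi|+\frac m2\sum\psi^2$ in a finite box. The optimality condition is \eqref{EL} in the box, and it forces $|\psi|\le6/m$. Subsequential limits solve \eqref{EL} on $\Z^3$. If $\psi,\psi'$ are solutions for $t,t'$ and $z=\psi-\psi'$, then on every edge
\begin{equation}\label{mono}
(\varsigma-\varsigma')\nabla z\ge(t-t')(|\nabla\phi|-|\nabla\phi'|).
\end{equation}
For uniqueness we follow \cite{BCN}. Take $t=t'$ and test the equation $mz=\dv(\varsigma-\varsigma')$ against $\chi^4z^3$, where $\chi$ is a cutoff at scale $k$. On each edge, $\nabla(\chi^4z^3)$ is a nonnegative multiple of $\nabla z$ plus a term bounded by $4|\nabla\chi|\max|\chi z|^3$, the maximum being over the two endpoints. H\"older's inequality gives $m\|\chi z\|_{\ell^4}\le C\|\nabla\chi\|_{\ell^4}\le Ck^{-1/4}$, so $z=0$. Therefore the finite-volume solutions converge, and $\psi$ is stationary. The reflection $x\mapsto-x$ gives the symmetry of its law.

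For another stationary field $\psi'$, we have $t|\nabla\phi'|-t|\nabla\phi|\ge\varsigma\nabla(\psi'-\psi)$ and $\frac m2(\psi'^2-\psi^2)\ge(\psi'-\psi)\dv\varsigma$. Summed over a large box, the right-hand sides cancel up to boundary terms. Taking expectations proves minimality, and $G(m)\to0$ by \eqref{cell}.

In (b), we have $\varsigma\nabla\ind_A=t|\nabla\ind_A|$, so the difference is at least $-\sum\varsigma\nabla\ind_Z=m\sum_Z\psi\ge m\sum_Z(s-y)$. For (e), sum $\dv\varsigma$ over the vertices of the cluster where $\phi$ is maximal. The sum is nonpositive, so $\max\phi\le\max y$ on the cluster. Likewise $\min\phi\geq\min y$.

Testing against $z$ in finite volume and using \eqref{mono} gives (c). Testing against the sign of $z$ shows that the change $\Delta_e\psi$ caused by flipping an edge $e$ satisfies $\sum_x|\Delta_e\psi(x)|\le C/m$. Both bounds pass to the limit by Fatou's lemma. By stationarity, $\sum_e\E|\Delta_e\psi(0)|\le C/m$. The average $X$ in (d) therefore satisfies $|\Delta_eX|\le C/(m|B|)$ and $\sum_e\E|\Delta_eX|\le C/m$, and the Efron--Stein inequality concludes.
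\end{proof}

The next proposition is the only place where we use $p<1$.

\begin{prop}[Pinned surfaces are not too flat]\label{P3}
Write $\psi_j$ for $\psi_m$ with $m=2^{-j}$, and let $g_j=2^jG(2^{-j})$. Then $g_j\ge cj^{1/44}$ for large $j$, and $g_j\le\|\psi_j\|_2^{9/4}$ for infinitely many $j$.
\end{prop}

\begin{proof}
Use $\psi_{j+1}$ as a competitor for $\psi_j$. By strong convexity,
$$g_{j+1}-g_j\ge2^j\cE(\psi_{j+1})+\tfrac12\|\psi_{j+1}-\psi_j\|_2^2.$$
For the first claim, it is thus enough to show that $g_{H^{11}}>W:=H^{1/4}$ for all large integers $H$. Suppose that this fails along a sequence $H\to\infty$. Then $g$ increases by at most $H^{-6}$ on some interval $[j_0,j_0+H^4]\subset[0,H^{11}]$. For $j_0<j\le j_0+H^4$, we get
\begin{equation}\label{block}
\cE(\psi_j)\le2^{1-j}H^{-6},\qquad\|\psi_j-\psi_{j_0}\|_2\le2/H,\qquad\|\psi_j\|_2^2,\ \|\psi_{j_0}\|_2^2\le2W.
\end{equation}

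\emph{Step 1: choice of a scale.} Let $b$ be uniform on $[0,1]$ and independent of $t$. Let $F_1(a)$ and $F_2(a)$ be the projections of $a-b$ on $[-H,0]$ and on $[0,H]$. Then $\Gamma=H+F_1-F_2$ is the function $(H-|a-b|)_+$. Set $r=r_j=H^22^j$ and
$$\chi(u)=\prod_{i=1,2}\Big(1-\frac{|u_i|}{2r}\Big)_+,\qquad f_k=F_k(\phi_j),\qquad Y_j=\sum_e\chi\,\sigma\,\nabla(f_1-f_2),$$
where $\chi$ is evaluated at the base of the edge. Summing by parts,
$$Y_j=-\sum_u\sum_{i=1,2}\big(\chi(u)-\chi(u-\be_i)\big)J_i(u),\qquad J_i(u)=\sum_{x\in\{u\}\times\Z}\sigma_i(x-\be_i)\,\Gamma(\phi_j(x)).$$
In $J_i(u)$, replace $\phi_j$ by $\phi_{j_0}$ and keep only the terms with $|y-b|\le H$. By \eqref{col} and \eqref{block}, the error in $L^1$ is at most $C+2\sum_{k\ge0}\E(|\psi_{j_0}|-k)_+\le CW$. The resulting field does not depend on $j$ and is bounded by $CH^2$. Its law is invariant under translations of $u$, because $b$ is uniform.

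The Fourier transform of $r^{-1}(\chi(\cdot)-\chi(\cdot-\be_i))$ at frequency $k\in[-\pi,\pi]^2$ is bounded by $C\min(r|k_i|,1/(r|k_i|))$. The squares of these bounds have a bounded sum over $j$. By the spectral theorem, the modified variables $Y_j/r_j$ have second moments that sum to at most $CH^4$. So we can fix one of our $H^4$ indices $j$ such that $\E|Y_j|\le CrW$. We drop this index from the notation.

\emph{Step 2: closing a few edges.} Let $P$ be the set of edges with base in $\{|u|_\infty\le r,\ -H\le y\le0\}$. Obtain $t'$ from $t$ by closing each open edge of $P$ independently with probability $\delta=1/(r\sqrt H)$. Primes denote quantities computed in $t'$. The law of $t'$ has a density with respect to that of $t$, with second moment $(1+C\delta^2)^{|P|}\le C$. Hence bounds in probability for a function of $(t,b)$ also hold for the same function of $(t',b)$.

Let $D=r^{-1}\sum_{k=1,2}\sum_{|u|_\infty\le2r+1}|f_k-f'_k|$. Replacing $f_k$ by $f_k'$ changes $\sum\chi\sigma\nabla f_k$ and $\sum\chi\sigma'\nabla f_k$ by at most $CD$, since $\sigma$ and $\sigma'$ are divergence-free. Therefore
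$$\sum\chi\sigma'\nabla f_1'\le\sum\chi t'|\nabla f_1|+CD,\qquad\sum\chi\sigma\nabla f_2\le\sum\chi t|\nabla f_2'|+CD.$$
Adding these inequalities, we obtain
\begin{equation}\label{signal}
\sum\chi(t-t')|\nabla f_1|\le Y-Y'+\sum\chi\big(S(f_1)+S'(f_2')\big)+\sum(t-t')|\nabla f_2'|+CD.
\end{equation}

We claim that the right-hand side is $o(r\sqrt H)$ in probability. This is known for $Y$ and $Y'$. The slack terms are $O(r^2H\cE(\psi))=o(r)$ in probability, by \eqref{col} and \eqref{block}. Given $t'$, each $t_e-t'_e$ has mean at most $C\delta$. Since $0\le f_2\le(y+\psi)_+$, we have $\E\sum_P|\nabla f_2|\le Cr^2W$, so the next term is $O(\delta r^2W)=o(r)$. In the same way, Lemma \ref{L1}(c) gives
$$\sum(\psi-\psi')^2=O\big(2^j\delta r^2H\sqrt W\big)=O(r^2/H)$$
in probability. By the Cauchy--Schwarz inequality, the vertices with $|y-b|\le H$ contribute $O(r)$ to $D$. At the other vertices, $|f_k-F_k(y)|\le(|\psi|-|y-b|+H)_+$, so they contribute $O(rW)$. This proves the claim.

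On the other hand, $\sum_Pt|\nabla f_1|\ge\sum_P\sigma\nabla f_1$. The latter sum differs from $\sum_P\sigma\nabla y$ by boundary terms of mean size $O(r^2\sqrt W)$. By the ergodic theorem, it is at least $cr^2H$ with probability tending to $1$. Given such $(t,b)$, the variable $\sum(t-t')|\nabla f_1|$ has mean at least $cr\sqrt H$ and variance at most $H$ times its mean. As $\chi\ge1/4$ on $P$, the left-hand side of \eqref{signal} is at least $cr\sqrt H$ with probability tending to $1$. This contradiction proves the first claim.

\emph{Step 3: the second claim.} Suppose that $g_j>\|\psi_j\|_2^{9/4}$ for all large $j$. Using $\psi_j$ as a competitor for $\psi_{j-1}$, we get $G(2^{1-j})\le(1+g_j^{-1/9})\,G(2^{-j})$. Since $g_j\to\infty$, it follows that $g_j$ grows geometrically. The product $\prod_j(1+g_j^{-1/9})$ then converges, which contradicts $G(m)\to0$.
\end{proof}

\section{Consequences of a facet in dimension three}\label{s4}

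In this section we assume that the face with normal $v$ is a facet. Let $\zeta^k=\be_k-v_k\be_3$ for $k=1,2$. There exist $\xi$ and $a>0$ such that the four points $\xi\pm a\zeta^k$ lie in the facet. By Proposition \ref{P2}, they are the means of stationary divergence-free flows $\sigma^{k,\pm}$. We define the slack with the average $\sigma$ of these four flows, and we set $\rho^k=(\sigma^{k,+}-\sigma^{k,-})/2a$. The field $\rho^k$ is bounded and divergence-free, and has mean $\zeta^k$. Since $0\le t|\nabla f|-\sigma^{k,\pm}\nabla f\le4S(f)$, we have
\begin{equation}\label{rho}
|\rho^k_e\,\nabla_ef|\le CS_e(f)\qquad\text{for every $f$ and every $e$.}
\end{equation}

We let $m\to0$ along the sequence given by the second claim of Proposition \ref{P3}, and we set $\psi=\psi_m$, $R=\|\psi\|_2$ and $n=R/G(m)$. Then
\begin{equation}\label{scales}
R\to\infty,\quad\frac nR\to\infty,\quad\cE(\psi)+\frac{mR^2}2=\frac Rn,\quad mn\ge R^{-5/4},\quad\log n\le CR^{99}.
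\end{equation}

We first modify $\psi$ on the finite clusters. Let $\pi(x)=x$ for $x\in\cC_p$. On a finite cluster, let $\pi$ be constant and equal to the vertex of $\cC_p$ closest to that cluster, ties being broken lexicographically. Let $L(x)$ be the least $k$ such that, for each neighbour $x'$ of $x$, an open path joins $\pi(x)$ to $\pi(x')$ in $x+[-k,k]^3$. We use three known facts on supercritical percolation.
\begin{enumerate}
\item[(F1)] The tails of $L(0)$ and of the diameter of a finite cluster decay faster than any power (see \cite[Section 7.4 and Theorem 8.21]{Gr}).
\item[(F2)] With probability at least $1-C\exp(-ck^{2/3})$, every finite set $Z\ni0$ that is connected by open edges and satisfies $|Z|\ge k$ has $|\partial^oZ|\ge c|Z|^{2/3}$ \cite[Appendix]{BBHK}.
\item[(F3)] With probability tending to $1$, the largest component of $\cC_p\cap[-k,k]^3$ has Cheeger constant at least $c/k$ \cite{MR,Pe}.
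\end{enumerate}
Set $\tf=\phi\circ\pi$ and $\tp=\tf-y$. As $\tf$ is constant on finite clusters, its level sets still satisfy Lemma \ref{L1}(b). Moreover,
\begin{equation}\label{fill}
\cE(\tp)\le R/n,\qquad\|\tp\|_{3/2}\le CR,\qquad\|\nabla\tp\|_1=o(R).
\end{equation}
The first bound is clear. The second follows from $\E|\psi(\pi(0))|^{3/2}\le R^{3/2}\sum_z\Prb(\pi(0)=z)^{1/4}$ and (F1). For the third, sum $|\nabla\phi|$ along the open paths when $L\le k$, and use H\"older's inequality otherwise. This gives $\|\nabla\tf\|_1\le Ck^3+CR\,\Prb(L(0)>k)^{1/3}$ for every $k$.

The aim of this section is to prove the two following propositions.

\begin{prop}[Typical displacements]\label{P4}
We have $\tp(0)/R\to0$ in probability.
\end{prop}

\begin{prop}[Large displacements]\label{P5}
We have $\displaystyle\lim_{K\to\infty}\limsup_{m\to0}R^{-2}\,\E\big[\tp(0)^2\,\ind_{\tp(0)>KR}\big]=0$.
\end{prop}

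Both proofs rely on a compactness lemma, which we prove at the end of the section. Fix a Lipschitz function $\kappa:\R\to[0,1]$ with support in $[-1,0]$ and equal to $1$ on $[-0.9,-0.1]$. Given a square $Q\subset\Z^2$ of side $r$, we write $2Q$ and $3Q$ for its concentric dilates. Given also $b$, $h$ and $f:\Z^3\to[-1,1]$, we set
$$\cW=\{x:\ u\in2Q,\ b-h\le y\le b\},\qquad U_f(u)=\frac1h\sum_{x\in\{u\}\times\Z}\kappa\Big(\frac{y(x)-b}h\Big)f(x).$$
By rescaling $Q$, we regard $U_f$ as a step function on the unit square.

\begin{lem}[Compactness of column sums]\label{L2}
Consider a sequence of parameters $(Q,b,h,\varepsilon)$ with $r\ge h\to\infty$ and $\varepsilon\to0$. Assume that there are stationary fields $\psi^0$ with $\|\psi^0\|_1+r\cE(\psi^0)=o(h)$. Then there are events $\Omega$, of probability tending to $1$, with the following property. Fix $\lambda>0$ and take, along any subsequence, configurations in $\Omega$ and functions $f$ such that
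$$\sum_{e\text{ in }2Q\times\Z}S_e(f)\le\lambda hr,\qquad\sum_{e\text{ in }\cW}|\nabla_ef|\le\varepsilon hr^2.$$
Then the functions $U_f$ are relatively compact in $L^1$, and their limit points have total variation at most $C\lambda$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{P4}]
Choose integers $r$ with $r/R\to\infty$, $r=o(n)$ and $r\ge nR^{-1/10}$.

\emph{Step 1: the field $\tp$ is almost independent of a slab.} For $I=\{a,\dots,a'-1\}$, let $\cF_I$ be generated by the edges whose base has $x_1\in I$. For $a\le j\le a'$, set
$$q(I,j)=\int_\R\Var\Big(\Prb\big(\tp(j\be_1)\le s\mid\cF_I\big)\Big)\,ds\le CR.$$
Let $\tp'$ be computed after resampling all the other edges. If $F$ is the distribution function of $\tp(0)$, conditional independence gives
\begin{equation}\label{cramer}
\E|\tp-\tp'|(j\be_1)=2\int F(1-F)-2q(I,j).
\end{equation}

Let $g$ be $\tp'$ or $|\tp-\tp'|$, and let $\rho$ be $\sigma$ or $\rho^1$, computed in the original configuration. The law of $(\rho,g)$ is invariant under translations by $\be_2$ and $\be_3$. For $j<j'$, summation by parts gives
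\begin{align}
\sum_{k=j}^{j'-1}\sum_i\E[\rho_i\nabla_ig(k\be_1)]&=\E\big[\rho_1((j'-1)\be_1)\,g(j'\be_1)\big]-\E\big[\rho_1((j-1)\be_1)\,g(j\be_1)\big]\nonumber\\
&=\E[\rho_1(0)]\,\big(\E g(j'\be_1)-\E g(j\be_1)\big)+o(R),\label{parts}
\end{align}
uniformly in $I,j,j'$. To justify the second line, replace $\rho_1$ by its average over an $\ell\times\ell$ square normal to $\be_1$. This costs at most $C\ell\|\nabla\tp\|_1=o(R)$. That average tends to $\E\rho_1(0)$ in $L^3$ as $\ell\to\infty$, and $g/R$ is bounded in $L^{3/2}$.

Take first $\rho=\sigma$ and $g=\tp'$. The two configurations agree in the slab, so \eqref{parts} shows that the expected slack of $\tf'$, summed over the vertices $k\be_1$ with $k\in I$, is at most $|I|R/n+o(R)$. The same bound holds for $\tf$. Now take $\rho=\rho^1$ and $g=|\tf-\tf'|$. By \eqref{rho}, $|\rho\nabla g|\le CS(\tf)+CS(\tf')$. Thus \eqref{cramer} and \eqref{parts} give
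$$|q(I,j)-q(I,j')|\le C|I|R/n+o(R)\qquad(a\le j,j'\le a').$$

If two intervals $I,I'$ are adjacent at $j$, then $\cF_I$ and $\cF_{I'}$ are independent, so that $q(I\cup I',j)\ge q(I,j)+q(I',j)$. The maximum $q_k$ of $q(I,j)$ over the intervals of length $k$ therefore satisfies
$$2q_k\le q_{2k}+CkR/n+o(R).$$
Starting from $k=r$ and iterating a large but fixed number of times, we get $q_r=o(R)$. For $|I|=r$, $a\leq j\leq a'$ and any $K$,
$$\E\big|\E[\tp(j\be_1)\mid\cF_I]-\E\tp(0)\big|\le(2KRq_r)^{1/2}+2\,\E(|\tp(0)|-KR)_+.$$
By \eqref{fill}, the left-hand side is $o(R)$. We define the stationary field
$$\psi^0(x)=\frac1r\sum_{I\ni x_1,\ |I|=r}\Big(\E[\tp(x)\mid\cF_I]-\E\tp(0)\Big).$$
Then $\|\psi^0\|_1=o(R)$. The intervals used at $x$ and at $x+\be_i$ are the same, except for one at each end when $i=1$. Jensen's inequality gives $\cE(\psi^0)\le\cE(\tp)+o(R)/r$. Hence $\|\psi^0\|_1+r\cE(\psi^0)=o(R)$.

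\emph{Step 2: the field $\tp$ varies slowly.} Let $\Delta(z)=\E|\tp(z)-\tp(0)|$. We claim that
$$\omega(\delta):=\limsup_{m\to0}\ \max_{|z|_\infty\le\delta R}\Delta(z)/R\longrightarrow0\qquad\text{as }\delta\to0.$$
Let $k=\lceil2\delta R\rceil$, with $\delta\le1$. By (F1) and (F3), with probability tending to $1$, the largest component of $\cC_p\cap[-2k,2k]^3$ contains $\cC_p\cap[-3k/2,3k/2]^3$ and has Cheeger constant at least $c/k$. If $M$ is a median of $\phi$ on this component, then $\sum|\phi-M|\le Ck\sum t|\nabla\phi|$ on it, and the right-hand side has mean at most $Ck^4$. The map $\pi$ is at most $Cl^3$-to-one on $\{L\le l\}$. By \eqref{fill} and H\"older's inequality, for each fixed $l$, the average of $\Delta(x-x')$ over $x,x'\in[-k,k]^3$ is at most
$$Cl^3k+CR\,\big(\Prb(L(0)>l)+o(1)\big)^{1/3}.$$
Averaging $\Delta(z)\le\Delta(z')+\Delta(z-z')$ over $|z'|_\infty\le k/2$ gives the same bound for each $|z|_\infty\le k/2$. The claim follows.

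\emph{Step 3: conclusion.} Fix $\delta\in(0,1)$ and $K\geq1$. Let $h=\delta R$ and $b=0$, let $Q$ have side $r$, and let $f$ be the projection of $\tf/(KR)$ on $[-1,1]$. By \eqref{col}, the slack of $f$ over $2Q$ has mean at most $Cr^2R/n=o(hr)$. By \eqref{fill}, $\E\sum_\cW|\nabla f|=o(hr^2)$. Step 1 allows us to apply Lemma \ref{L2} with $\lambda$ arbitrarily small. Hence the $L^1$ distance from $U_f$ to its spatial mean tends to $0$ in probability, and so in expectation.

Let $B=\{u\in Q,\ -h\le y\le0\}$. On $B$ we have $\E|KRf-\tp|\le h+CRK^{-1/2}$. Also, $U_f(u)/\!\int\kappa$ is, up to $o(1)$, a weighted average of $f$ over a column of $B$. By Step 2, there is therefore a random number $M$ such that, for small $m$,
$$\E\,\frac1{|B|}\sum_B|\tp-M|\le\eta R,\qquad\text{where }\eta=C\big(\delta+\omega(\delta)+K^{-1/2}\big).$$
Let $\theta_B$ be the density of $\cC_p$ in $B$, which tends to $\theta_p>0$ in probability. By Lemma \ref{L1}(e), the average of $\psi$ over $B$ differs from $\theta_BM$ by at most $\eta R+C$ in $L^1$. This average is centred, and by Lemma \ref{L1}(d) and \eqref{scales} its variance is at most
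$$\frac C{m^2r^2h}\le\frac C\delta R^{17/10}=o(R^2).$$
Hence $\Prb(|M|>\sqrt\eta R)\le C\sqrt\eta+o(1)$, and then $\Prb(|\tp(0)|>2\sqrt\eta R)\le C\sqrt\eta+o(1)$. Since $\eta$ can be made arbitrarily small, the proposition follows.
\end{proof}

We turn to Proposition \ref{P5}. The covering argument is modelled on that of Caffarelli and Peral \cite{CP}. Let $h$ be a large power of $2$. Set $A=\{\tf>h\}$, and let $V(u)$ be the number of vertices of $A$ with $y\le0$ in the column of $u$. Then $\E V(u)\le\E(\tp(0)-h/2)_+$. A \emph{tile} is a dyadic square of side $h$. It is \emph{heavy} if its columns contain at least $c_0h^3$ vertices of $A\cap\cC_p$ with $-0.9h\le y\le-0.1h$. For a suitable $c_0>0$, every tile satisfies
\begin{equation}\label{heavy}
\Prb(\tp(0)>2h)\le\Prb(\text{the tile is heavy})+Ch^{-200}.
\end{equation}

To see this, take $x$ in a central column of the tile with $|y(x)+h/2|\le1$. By (F1) and (F2), outside an event of probability $Ch^{-200}$, we have $L(x)\le h/100$, and the inequality of (F2) holds for the sets of size at least $\sqrt h$ that contain $z=\pi(x)$. If $\tp(x)>2h$, then $z\in A\cap\cC_p$. For $k\le h/20$, let $Z_k$ be the open component of $z$ in $A\cap(z+[-k,k]^3)$. By Lemma \ref{L1}(b), at least half of the edges of $\partial^oZ_k$ lead into $A$, hence into $Z_{k+1}$. Thus $|\partial^oZ_k|\le12(|Z_{k+1}|-|Z_k|)$. The size of $Z_k$ increases by at least $1$ at each step, and by at least $c|Z_k|^{2/3}$ once $k\ge\sqrt h$. It reaches $c_0h^3$ for some $k\le h/20$, which proves \eqref{heavy}.

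\begin{lem}[Sparse excursions are very sparse]\label{L3}
There is a constant $C_1$ such that, for every $\delta\in(0,1)$, the following holds for $K$ large and $m$ small. If $KR\le h\le r\le n$ and $Q$ is a dyadic square of side $r$, then with probability at least $1-h^{-200}$,
\begin{equation}\label{impl}
\sum_{3Q}V\le\delta hr^2\quad\Longrightarrow\quad\text{the proportion of heavy tiles in $Q$ is at most }C_1\delta^2.
\end{equation}
\end{lem}

\begin{proof}
It is enough to consider a sequence of parameters with $h/R\to\infty$. Let $\varepsilon=(R/h)^{1/2}$, $b=0$ and $\HH=\{y>0\}$. We call a set \emph{admissible} if it differs from $\HH$ by a finite subset of $3Q\times\Z$. In this proof, capacities count only the edges that touch $3Q\times\Z$. Let $\Phi=\sum\sigma\nabla\ind_\HH$, summed over these edges. Since $\sigma$ is divergence-free, every admissible $E$ satisfies $\cp(E)=\Phi+\sum S(\ind_E)$. We compare two minimal cuts. The first is
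$$T=\min\Big\{\cp(E)+m\sum_{\HH\setminus E}y:\ E\text{ admissible},\ |E\triangle\HH|\le\varepsilon hr^2\Big\}.$$
The second, $T^*$, is the least capacity of an admissible set $A^*$ such that
\begin{enumerate}
\item[(i)] $|A^*\triangle\HH|\le2\delta hr^2$ and $\sum_\cW|\nabla\ind_{A^*}|\le\sqrt\varepsilon\,hr^2$;
\item[(ii)] a proportion larger than $C_1\delta^2$ of the tiles of $Q$ carry at least $c_0h^3$ vertices of $A^*$ with $-0.9h\le y\le-0.1h$.
\end{enumerate}
Both classes of sets are deterministic. If the second one is empty, we set $T^*=\infty$.

\emph{Step 1: a failure of \eqref{impl} makes $T^*$ small.} Assume that \eqref{impl} fails, and let $E$ achieve $T$. The set $A\setminus E$ has at most $2\delta hr^2$ vertices over $3Q$. So there is a square $Q'$, strictly between $2Q$ and $3Q$, whose boundary columns contain at most $C\delta hr$ of them. Let $Z$ be the part of $A\setminus E$ over $Q'$, and let $A^*=E\cup Z$. By submodularity of the capacity inside $Q'\times\Z$,
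$$\cp(A^*)-\cp(E)\le\cp(A)-\cp(A\setminus Z)+C_0\delta hr$$
for a numerical constant $C_0\geq1$. By Lemma \ref{L1}(b), $\cp(A^*)\le T+C_0\delta hr$.

The set $A^*$ satisfies (ii) and the first half of (i). For the second half, note that $E$ has at most $C\varepsilon hr^2$ boundary edges in $\cW$. Apply Lemma \ref{L1}(b) to the part of $A$ in the box $\{u\in3Q,\ -2h\le y\le h\}$. It shows that $A$ has at most $Cr^2$ open boundary edges in this box. Let $k=h^{1/10}$. A boundary edge of $A$ whose base $x$ has $L(x)\le k$ lies within distance $k$ of an open one. By (F1), outside an event of probability $h^{-201}$, at most $r^2$ vertices of $\cW$ have $L>k$. Then $A$ has at most $Ck^3r^2\le\varepsilon hr^2$ boundary edges in $\cW$. Outside that event, a failure of \eqref{impl} therefore implies
\begin{equation}\label{small}
T^*\le T+C_0\delta hr.
\end{equation}

\emph{Step 2: typical values.} Let $E$ coincide over $3Q$ with $\{\phi>s\}$, where $s$ is uniform on $[0,1]$. Then $\E|E\triangle\HH|\le CRr^2=o(\varepsilon hr^2)$. By \eqref{col} and the coarea formula, the slack of $\ind_E$ inside $3Q\times\Z$ has mean at most $Cr^2\cE(\psi)$. The edges leaving $3Q\times\Z$ add at most $CRr$ to this mean. The term $m\sum_{\HH\setminus E}y$ has mean at most $CmR^2r^2$. By \eqref{scales}, these three quantities are $O(Rr)$. Hence $T\le\Phi+o(hr)$ in probability.

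Next apply Lemma \ref{L2} with $\psi^0=\psi$ and with $\sqrt\varepsilon$ in place of $\varepsilon$. We claim that eventually $T^*\ge\Phi+3C_0\delta hr$ on $\Omega$. Otherwise, there is a subsequence of configurations and of sets $A^*$ along which $U_{\ind_{A^*}}$ converges in $L^1$ to a function $U$ with $\|U\|_{L^1}\le2\delta$ and total variation at most $C\delta$. By the Sobolev inequality in the square, $\|U\|_{L^2}\le C\delta$. Let $\alpha>C_1\delta^2$ be the proportion in (ii). Integrating over the corresponding tiles, we get $c_0\alpha\le C\delta\sqrt\alpha+o(1)$. This is impossible if $C_1$ is large enough, and the choice of $C_1$ does not depend on $\delta$.

\emph{Step 3: concentration.} We may assume $T^*<\infty$. The sets in both classes have at most $Chr^2$ boundary edges that touch $3Q\times\Z$. By Talagrand's inequality, $T$ and $T^*$ are within $\delta hr/4$ of their medians, outside an event of probability $8e^{-c\delta^2h}$. By Step 2, the medians eventually differ by at least $(3C_0-1)\delta hr$. So \eqref{small} has probability at most $8e^{-c\delta^2h}$, and the lemma follows.
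\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Fix $\delta$ with $\alpha:=C_1\delta^2<1$. Let $h\ge KR$ be a power of $2$, and let $Q_0$ be a dyadic square of side $\max(h,2^{\lfloor\log_2n\rfloor})$. We bound the expected proportion of heavy tiles in $Q_0$.

If this proportion exceeds $\alpha$, then the average of $\psi_+$ over $\{u\in Q_0,\ -h\le y\le0\}$ is at least $c\alpha h$. The mean of this average is at most $R$. For $K$ large, Lemma \ref{L1}(d) and \eqref{scales} bound the probability of this event by $C_\delta/(m^2n^2h^3)\le C_\delta R^{5/2}h^{-3}$.

Otherwise, the heavy tiles are covered by the maximal dyadic subsquares $Q$ in which their proportion exceeds $\alpha$. These squares are disjoint, their sides lie between $h$ and $n$, and by maximality the proportion in each is at most $4\alpha$. Those for which \eqref{impl} fails cover an expected proportion at most $Ch^{-200}\log n$ of $Q_0$. The others lie in the set where the Hardy--Littlewood maximal function of $V\ind_{3Q_0}$ exceeds $c\delta h$. Their total area is thus at most $C(\delta h)^{-1}\sum_{3Q_0}V$. With \eqref{heavy} and \eqref{scales}, we obtain
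$$\Prb(\tp(0)>2h)\le\frac{C\delta}h\,\E\big(\tp(0)-h/2\big)_++CR^{99}h^{-200}+C_\delta R^{5/2}h^{-3}.$$
Multiplying by $h^2$ and summing over the powers of two $h\ge KR$ gives
$$\E\big[\tp(0)^2\,\ind_{\tp(0)>4KR}\big]\le C\delta\,\E\big[\tp(0)_+^2\big]+o(R^2),$$
where $K$ depends on $\delta$ but $C$ does not. The expectation on the right is finite, because $|\tp|\le6/m+3L$. Using this inequality with one small $\delta$, we get $\E[\tp(0)_+^2]\le CR^2$. Letting $\delta\to0$ then proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Choose integers $\ell\to\infty$ with $\ell^2(\varepsilon+1/h)\to0$. Let $\chi_0$ be a smooth function with compact support in the open unit square, and let $N=\|\nabla\chi_0\|_\infty$. Define $\chi$ on $\Z^2$ by rescaling $\chi_0$ to $Q$ and averaging it over squares of side $\ell^2$. Then $|\nabla\chi|\le CN/r$ and $|\nabla\nabla\chi|\le CN/(r\ell^2)$. Set $\kappa^0=\kappa((\phi^0-b)/h)$ and $\kappa^y=\kappa((y-b)/h)$. Since $\psi^0$ is integrable, $\chi\kappa^0$ has almost surely finite support. Thus, for $k=1,2$,
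$$\sum_e\rho^k_e\,\nabla_e(\chi\kappa^0f)=0.$$

We expand the gradient of the product. By \eqref{rho}, the term with $\nabla f$ is at most $C\lambda hr\|\chi_0\|_\infty$. The term with $\nabla\kappa^0$ is at most $CNX_1$, where $X_1=\sum_{2Q\times\Z}|\rho^k\nabla\kappa^0|$. The remaining term is $\sum_x\sum_{i=1,2}\rho^k_if\kappa^0\nabla_i\chi$. We make three replacements in it.
\begin{itemize}
\item We replace $\kappa^0$ by $\kappa^y$. The error is at most $CNX_2$, where $X_2=r^{-1}\sum_{2Q\times\Z}|\kappa^0-\kappa^y|$.
\item We replace $\rho^k$ by its average $\bar\rho^k$ over cubes of side $\ell$. The error is at most
$$C\ell\sum|\nabla(f\kappa^y\nabla\chi)|\le C\ell\,\big(\varepsilon hr^2+r^2+hr^2\ell^{-2}\big)\,N/r=o(hr)N.$$
\item We replace $\bar\rho^k$ by $\zeta^k$. The error is at most $CNX_3$, where $X_3=r^{-1}\sum_\cW|\bar\rho^k-\zeta^k|$.
\end{itemize}
The variables $X_1,X_2,X_3$ depend neither on $f$ nor on $\chi_0$. Their means are $o(hr)$, by \eqref{col}, \eqref{rho} and the ergodic theorem. We choose the events $\Omega$ so that these variables are uniformly $o(hr)$ on them.

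After the replacements, the term becomes $h\sum_uU_f(u)\nabla_k\chi(u)$. Move the averaging from $\chi$ to $U_f$. The average of $U_f$ over squares of side $\ell^2$ changes by $O(\ell^{-2})$ between neighbours, so the sum can be replaced by an integral. This average also differs from $U_f$ by at most $C\ell^2(\varepsilon+1/h)$ in $L^1$. We conclude that, uniformly in $\chi_0$,
\begin{equation}\label{allard}
\Big|\int U_f\,\partial_k\chi_0\Big|\le C\lambda\|\chi_0\|_\infty+o(1)\|\nabla\chi_0\|_\infty.
\end{equation}
This bounds the total variation of any limit point.

Compactness follows as in Allard's strong constancy lemma \cite{Al}. By \eqref{allard} and the Hahn--Banach theorem, $\partial_kU_f=\mu_k+\dv\nu_k$, where the measures $\mu_k$ have bounded mass and the measures $\nu_k$ have mass $o(1)$. The same holds for the function $U$ obtained by multiplying $U_f$ by a fixed smooth cutoff and mollifying it slightly. In $\R^2$,
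$$U=\sum_k\Delta^{-1}\partial_k\mu_k+\sum_k\Delta^{-1}\partial_k\dv\nu_k.$$
The first sum is a convolution with a locally integrable kernel, so it is relatively compact in $L^1_{\rm loc}$. The second tends to $0$ in measure, by the weak type $(1,1)$ bound for singular integrals. As the cutoff is arbitrary and the functions $U_f$ are uniformly bounded, they are relatively compact in $L^1$.
\end{proof}

\section{The cost of a tilt in dimension four and higher}\label{s5}

In this section $d\ge4$, we write $D=d-1$, and the constants depend only on $d$.

\begin{prop}[Linear cost of a tilt]\label{P6}
For every $\varepsilon>0$ there is $p_0<1$ such that, for all $p\ge p_0$ and all $s\in\R^D$ with $|s|_1\le1$,
$$\beta_p(s,1)\ge\beta_p(0,1)+(1-\varepsilon)|s|_1.$$
\end{prop}

Let $N=2^K$ and $\Lambda=\{0,\dots,N-1\}^D$, and let $\partial\Lambda$ be the inner boundary of $\Lambda$. A set $A\subset\Lambda\times\Z$ is \emph{$s$-admissible} if it differs from $\{x:(s,1)\cdot x>0\}$ by a finite set disjoint from $\partial\Lambda\times\Z$. Let $\partial A$ be its edge boundary in the graph $\Lambda\times\Z$, and let $T_s$ be the least number of open edges in $\partial A$ over these sets. We have
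\begin{equation}\label{lln}
\E T_s/N^D\to\beta_p(s,1)
\end{equation}
by Proposition \ref{P2}. Indeed, the lower bound comes from the flux of an optimal stationary flow. The upper bound comes from the set $\{x:(s,1)\cdot x+\psi(x)>b\}$, corrected over $\partial\Lambda$, where $\psi$ is bounded and nearly optimal in \eqref{cell} and $b$ is uniform on $[0,1]$.

For $w:\Lambda\to[0,\infty)$, define $T^w(t)$ like $T_0$, except that a closed edge with base in the column of $u$ now costs $\min(w(u),1)$. We prove the next lemma after the proposition.

\begin{lem}[Weighted concentration]\label{L4}
Let $U\subset\Lambda$ and $\lambda,z>0$. Let $t$ and $t'$ be two percolation configurations of parameter $p$, coupled so as to agree outside the columns of $U$. Then
$$\Prb\big(T^w(t')>T^{w+\lambda\ind_U}(t)+z\big)\le2e^{-\lambda z/2}.$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{P6}]
Let $A$ achieve $T_s$, with $|\partial A|$ minimal among such sets. We call two edges adjacent if they lie in a common unit square. Each component of $\partial A$ meets every unit square in an even number of edges, so it is the edge boundary of a set. The edges of $\partial A$ inside $\partial\Lambda\times\Z$ all lie in one component. Any other component could be erased by flipping the finite set that it encloses. Hence $\partial A$ is connected.

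\emph{Step 1: walls.} Let $A_u\subset\Z$ be the trace of $A$ on the column of $u$. We call $u$ \emph{active} if $A_u$ is not a half-line, or if $A_u\ne A_{u'}$ for a neighbour $u'$. We call $X\subset\Lambda$ \emph{full} if it is connected, contains $\partial\Lambda$, and contains all the $*$-neighbours (for the $\ell^\infty$ distance) of its active sites. For a full set $X$, let $\partial_XA$ be the set of edges of $\partial A$ with an endpoint over $X$. Both endpoints then lie over $X$. We set
$$M(X)=|\partial_XA|,\qquad e(X)=M(X)-|X|\ge0.$$

The set $\partial_XA$ is connected. Indeed, each of its components meets each unit square over $X$ in an even number of edges. So the parity of its number of vertical edges in the column of $u$ is the same for all $u\in X$. For the component attached to $\partial\Lambda\times\Z$ this number is odd, and that component therefore contains the only edge of $\partial A$ over each inactive site of $X$. Any other component would lie over active sites only, and would be a whole component of $\partial A$.

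Thus $\partial_XA$ is a connected set of at least $N^{D-1}$ edges that contains a fixed edge. There are at most $C^M$ such sets of size $M$. Given $\alpha>0$, if $p$ is close enough to $1$, a union bound shows that with probability tending to $1$ as $N\to\infty$,
\begin{equation}\label{animal}
\text{for every full $X$, at most $\alpha M(X)$ edges of $\partial_XA$ are closed.}
\end{equation}

Let $X$ be full or empty, and let $Y\supset X\cup\partial\Lambda$ be connected. Add to $Y$ the $*$-components of active sites that meet it, together with their $*$-neighbours. The resulting set $\overline Y$ is full. Each added site is within distance $1$ of an active site of $\overline Y\setminus X$, and there are at most $2(e(\overline Y)-e(X))$ such active sites. With $C_2=2\cdot3^D$, this gives
$$|\overline Y|\le|Y|+C_2\big(e(\overline Y)-e(X)\big).$$
From now on, $X$ is a full set that maximises $2C_2e(X)-|X|$, and $M=M(X)$. Comparing $X$ with $\overline{\partial\Lambda}$ and with $\overline Y$, we find
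\begin{equation}\label{maxi}
M\le C\big(e(X)+N^{D-1}\big),\qquad M(\overline Y)\le M+3|Y|\quad\text{for every connected }Y\supset X.
\end{equation}

\emph{Step 2: removing the walls.} Let $a(u)=|\Z_{>0}\setminus A_u|-|A_u\cap\Z_{\le0}|$. Consider the function on the edges of $\Lambda$ equal to $\nabla a$ when both endpoints lie in $X$, and to $0$ otherwise. On each unit square it equals either $\nabla a$ or $0$, because $X$ is full. It is therefore the gradient of a function $\tau:\Lambda\to\Z$ with $\tau=a$ on $X$. In particular $\tau(0)=0$. The values of $\tau$ on $\partial\Lambda$ give the first of the inequalities
\begin{equation}\label{tv}
|s|_1N^D-CN^{D-1}\le\sum|\nabla\tau|\le e(X).
\end{equation}
The second holds because $|a(u)-a(u')|$ is at most the number of edges of $\partial A$ between the two columns.

Let $A'$ have columns $\Z_{>0}$ over $X$ and $A_u-\tau(u)$ elsewhere, and let $t^\tau_i(u,x_d)=t_i(u,x_d+\tau(u))$. The set $A'$ is $0$-admissible. Its boundary consists of one edge over each site of $X$ and of the shifted edges of $\partial A\setminus\partial_XA$. The latter have in $t^\tau$ the states that they had in $t$.

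\emph{Step 3: coarse graining the shift.} For $0\le k\le K$, let $\tau_k$ be equal, on each dyadic cube of side $2^k$, to the lower median of $\tau$ on that cube. Let $\tau_{K+1}=0$ and $U_k=\{\tau_k\ne\tau_{k+1}\}$. The $L^1$ Poincar\'e inequality, \eqref{tv} and $M\geq N^{D-1}$ give $|U_k|\le C2^kM$. They also show that the jumps of $\tau_k$ between adjacent cubes have total size at most $\mu_k:=\lceil CM2^{-k(D-1)}\rceil$.

For $k<K$, the parent of each cube of $U_k$ meets $X$. So, for every $k\le K$, the set $X\cup U_k$ lies in a connected set of size at most $C2^kM$. By \eqref{animal} and \eqref{maxi},
\begin{equation}\label{closed}
\text{at most $C\alpha2^kM$ closed edges of $\partial A$ lie over $U_k$.}
\end{equation}

We now count the possible functions $\tau_k$ for a given $M$. Such a function is determined by its value at $0$, which lies in $[-M,M]$, and by a list of at most $\mu_k$ unit jumps. Each jump is specified by a sign, a site of $X$, and a face of the cube of that site. Order these sites along a walk of length $2M$ that starts at $0$ and visits $X$. Their successive differences then have total length at most $2M$. Hence there are at most
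$$(2M+1)\,(C+CM/\mu_k)^{D\mu_k}\le e^{C(k+1)\mu_k}$$
choices for $\tau_k$. Since $D\ge3$, the sequence $(\tau_j)_{j\ge k}$ belongs to a deterministic set of size at most $\exp(C(k+1)4^{-k}M)$.

\emph{Step 4: undoing the shift.} For a constant $B\geq1$, set
$$\lambda_k=B2^{-5k/4},\qquad z_k=\varepsilon M2^{-k/4},\qquad w_k=\sum_{j=k}^K\lambda_j\ind_{U_j}.$$
For a deterministic sequence $(\tau_j)_{j\ge k}$, the configurations $t^{\tau_k}$ and $t^{\tau_{k+1}}$ have the law of $t$ and agree outside the columns of $U_k$. By Lemma \ref{L4},
\begin{equation}\label{chain}
T^{w_{k+1}}(t^{\tau_{k+1}})\le T^{w_k}(t^{\tau_k})+z_k
\end{equation}
outside an event of probability $2\exp(-B\varepsilon M2^{-3k/2}/2)$. Choose $B$ large, depending on $\varepsilon$. By Step 3, the probability that \eqref{chain} fails for some $k$, some $M\ge N^{D-1}$ and some possible sequence is at most
$$2(K+1)\sum_{M\ge N^2}\exp(-MN^{-3/2}),$$
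which tends to $0$. Summing \eqref{chain} over $k$, we get $T_0\le T^{w_0}(t^\tau)+C\varepsilon M$ with probability tending to $1$.

Finally, use $A'$ as a competitor for $T^{w_0}(t^\tau)$. By \eqref{animal} and \eqref{closed},
$$T^{w_0}(t^\tau)\le|X|+T_s-(1-\alpha)M+C\alpha M\sum_k2^k\lambda_k\le T_s-e(X)+CB\alpha M.$$
We take $\alpha=\varepsilon/B$, which fixes $p_0$ independently of $s$. We may assume that $\varepsilon$ is small. By \eqref{maxi} and \eqref{tv}, with probability tending to $1$,
$$T_s\ge T_0+e(X)-C\varepsilon M\ge T_0+(1-C\varepsilon)|s|_1N^D-CN^{D-1}.$$
Since $T_s\geq0$ and $T_0\le N^D$, we can take expectations and apply \eqref{lln}. This proves the proposition with $C\varepsilon$ in place of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L4}]
If $\lambda\ge1$, then $T^w(t')\le T^{w+\lambda\ind_U}(t)$ always holds, so we assume $\lambda<1$. We condition on the edges outside the columns of $U$. By monotone approximation, we may restrict the admissible sets to bounded heights. Choose $b$ such that
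$$\Prb(T^w>b)\le e^{-\lambda z/2}\le\Prb(T^w\ge b),$$
and let $\mathcal S=\{T^w\ge b\}$. Let $A'$ achieve $T^{w+\lambda\ind_U}(t)$. On a closed edge $e\in\partial A'$ with base over $u\in U$, set $\alpha_e=1-\min(w(u),1)$, and set $\alpha_e=0$ elsewhere.

Removing $\lambda\ind_U$ from the weight lowers the cost of $A'$ by $\sum_e\min(\lambda,\alpha_e)\ge\lambda\|\alpha\|_2^2$. Changing $t$ into another configuration $\bar t$ then raises it by at most $\sum_e\alpha_e\ind_{t_e\ne\bar t_e}$. Optimising over $\bar t\in\mathcal S$, we get
$$b\le T^{w+\lambda\ind_U}(t)-\lambda\|\alpha\|_2^2+\|\alpha\|_2\,d(t,\mathcal S)\le T^{w+\lambda\ind_U}(t)+\frac{d(t,\mathcal S)^2}{4\lambda}.$$
By \eqref{tal}, $\Prb(T^{w+\lambda\ind_U}(t)\le b-z)\le e^{-\lambda z}/\Prb(\mathcal S)\le e^{-\lambda z/2}$. The event in the lemma implies either this event or $T^w(t')>b$.
\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{s6}

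\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $\W$ has a facet. Up to a lattice symmetry and a dilation, its normal $v$ has the form used in section \ref{s3}. Let $m\to0$ along the sequence of section \ref{s4}. Propositions \ref{P4} and \ref{P5} give $\E[\tp(0)_+^2]=o(R^2)$. We have $\psi=\tp$ on $\cC_p$. By Lemma \ref{L1}(e) and (F1), the finite clusters contribute a bounded amount to $\E[\psi(0)^2]$. As the law of $\psi(0)$ is symmetric,
$$R^2=2\,\E[\psi(0)_+^2]\le2\,\E[\tp(0)_+^2]+C=o(R^2)+C.$$
This contradicts $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $p_0$ from Proposition \ref{P6}, and let $\xi\in[-1+\varepsilon,1-\varepsilon]^{d-1}\times\{\beta_p(\be_d)\}$. The convex homogeneous function $v\mapsto\beta_p(v)-\xi\cdot v$ vanishes at $\be_d$ and is nonnegative near $\be_d$. It is therefore nonnegative everywhere, so $\xi$ lies in the face with normal $\be_d$. Since $\beta_p(\be_i)\le1$, the convex body $\W$ is contained in $[-1,1]^d$, and its surface area is at most that of this cube. The second statement follows by symmetry.
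\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The norm $\beta_p$ is differentiable at $v$ exactly when the face with normal $v$ is a point. Moreover, $\gamma(p)$ is the maximum of $\xi_1$ over the face with normal $\be_d$.

Let $d=3$. The faces with normals $\be_3$ and $(1,1,1)$ are invariant under the rotations about these vectors by $\pi/2$ and by $2\pi/3$ respectively. They cannot be segments, so by Theorem \ref{T1} they are points. The first lies on the vertical axis, whence $\gamma(p)=0$. For $d\ge4$, Theorem \ref{T2} gives $1-\varepsilon\le\gamma(p)\le1$ for all $p\ge p_0$.
\end{proof}

\end{document}
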